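\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bd}{\boldsymbol{\delta}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pin}{\mathsf{in}}
\newcommand{\pout}{\mathsf{out}}
\newcommand{\NLk}{\textsc{NestedLookup}_k}
\DeclareMathOperator{\poly}{poly}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
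\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\title{Reachability Lower Bounds Beyond Shortcuts:\\ the Exponent $2/3$ in CONGEST and a Barrier for Parallel Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds for shortcuts limit one approach to parallel and distributed reachability. This paper proves two lower bounds that apply to every algorithm.

In the CONGEST model, for every $\lambda<2/3$ there is $c>0$ such that directed reachability needs $\Omega(n^\lambda)$ rounds on networks of diameter $D=O(n^{\lambda-c})$. The same holds for exact shortest paths in weighted undirected graphs. Hence neither problem has an $\tilde O(\sqrt n+D)$-round algorithm, and the known bound $\tilde O(n^{2/3}+D)$ has the best possible exponent among bounds of the form $n^\lambda+D$. This result is unconditional.

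On a PRAM, we show that reachability with almost-linear work and subpolynomial depth would save a square root over brute force in the parallel evaluation of a simple recursion, whenever its base case is a small branching program. We prove that no polynomial saving is possible when the base case is a black box. Under the new hypothesis that seeing the program does not help, every reachability algorithm with $n^{2-\epsilon}$ work has polynomial depth, even on sparse DAGs.

Both results come from one construction, in which a DAG with $n^{1+\epsilon}$ vertices and edges evaluates a recursion with about $n^2$ possible stack contents.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Directed reachability takes linear time sequentially, but it has resisted efficient parallelization for decades. Repeated squaring has polylogarithmic depth and at least quadratic work, a situation known as the \emph{transitive closure bottleneck}~\cite{KR90}. With almost-linear work, the depth bound for sparse graphs is $n^{1/2+o(1)}$~\cite{JLS19}.

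Distributed computing has a similar gap. On a network of diameter $D$, minimum spanning trees and approximate undirected shortest paths take $\tilde O(\sqrt n+D)$ rounds~\cite{BFKL21}, which is optimal~\cite{PR00,Elk06,DHK12}. For directed reachability and exact shortest paths, a series of algorithms has approached this bound without reaching it for all $D$~\cite{GU15,JLS19,CM22,CF23}.

The usual explanation for both gaps is that good \emph{shortcuts} need not exist. A shortcut is a set of edges from the transitive closure, added to reduce the diameter. Hesse~\cite{Hes03} showed that shortcuts of linear size can leave a polynomial diameter. Haeupler, Roeyskoe and Zhang~\cite{HRZ26} isolated the \emph{certified} shortcuts, which cover the efficient constructions they examine. They proved that a search on a graph augmented by a certified shortcut of near-linear size can need depth $\tilde\Omega(n^{1/4})$.

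These bounds leave other algorithms untouched. A shortcut must serve all pairs of vertices, whereas an algorithm has one source to serve and can adapt to what it has already found. For instance, the recent streaming algorithm of~\cite{HLMT26} uses a shortcut far too large to store and recovers only the parts it needs. So it is natural to ask whether the gaps belong to reachability itself or only to the shortcut approach.

\subsection{Our Results}
\label{sec:results}

We show that the distributed gap is inherent. We show the same for the parallel gap under a hypothesis that we introduce and prove in the black-box model.

\subsubsection{Distributed Reachability}

\begin{theorem}
\label{thm:congest}
For every $\lambda\in(0,2/3)$ there is $c>0$ such that the following holds. Every randomized CONGEST algorithm for directed $s$-$t$ reachability needs $\Omega(n^\lambda)$ rounds on some $n$-vertex network of diameter $O(n^{\lambda-c})$. The same is true for the exact $s$-$t$ distance in undirected graphs with weights in $[n^3]$.
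\end{theorem}

Applying the theorem with a slightly larger $\lambda$ gives the following.

\begin{corollary}
\label{cor:congest}
For $\lambda<2/3$, neither problem can be solved in $(n^\lambda+D)\cdot n^{o(1)}$ rounds. In particular, neither can be solved in $\tilde O(\sqrt n+D)$ rounds.
\end{corollary}

The exponent $2/3$ is tight. Both problems can be solved in $\tilde O(\sqrt nD^{1/4}+D)$ rounds~\cite{GU15,CM22}, and $\sqrt nD^{1/4}\le\max\{n^{2/3},D\}$.

\subsubsection{Nested Lookups}

The hardness in both models comes from a recursion with two calls. The first call computes an address, and the second looks it up.

\begin{definition}
\label{def:nested}
Let $k,J\ge1$ and $\Sigma=\{0,1\}^k$. A \emph{node} is a string over $\Sigma\cup\{\bot\}$ of length at most $J$, and a \emph{leaf} is a node of length $J$. An input assigns a value $F(\sigma)\in\{0,1\}^{Jk+1}$ to every leaf $\sigma$. A node $\sigma$ of length $i<J$ receives a value $F(\sigma)\in\{0,1\}^{ik+1}$ as follows. Split $F(\sigma\bot)$ into an \emph{address} $u\in\Sigma$ and a \emph{mask} $\mu\in\{0,1\}^{ik+1}$, and set
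\[
F(\sigma)=\mu\oplus\big(\text{the first $ik+1$ bits of }F(\sigma u)\big).
\]
The output is the single bit $F(\emptyset)$.
\end{definition}

Think of $k$ as a large constant. Following the recursion reads $2^J$ leaves, one after another. Brute force reads all $(2^k+1)^J\approx2^{kJ}$ leaves at once and finishes in $J$ further steps. If the leaves can only be queried, any polynomial saving over brute force costs exponentially many rounds.

\begin{theorem}
\label{thm:query}
Let $0<\gamma<1$. Suppose that a randomized algorithm queries at most $2^{\gamma kJ}$ leaves in expectation and outputs $F(\emptyset)$ with probability at least $3/5$ on a uniformly random input. Then it uses at least $\frac15\exp((1-\gamma)^2J/4)$ rounds of queries.
\end{theorem}

\subsubsection{Parallel Reachability}

In the problem $\NLk$, the input is $J$ together with a branching program $\varphi$ with at most $2^{\sqrt J}$ nodes. Given a leaf $\sigma$ and an index $\iota$, the program outputs the bit $F(\sigma)_\iota$. The goal is to compute $F(\emptyset)$. Programs of this size can evaluate, for example, any polynomial-size circuit of polylogarithmic depth on these $O(kJ)$ input bits.

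\begin{theorem}
\label{thm:reduction}
Let $1\le\rho<2\gamma<2$. There are arbitrarily large $k$ such that the following holds for all $\beta>0$. If $s$-$t$ reachability in $n$-vertex DAGs with at most $n$ edges can be solved with work $O(n^\rho)$ and depth $O(n^\beta)$, then $\NLk$ can be solved with work $O(2^{\gamma kJ})$ and depth $O(2^{\beta kJ})$.
\end{theorem}

Thus almost-linear work and subpolynomial depth for reachability would give depth $2^{o(J)}$ with about the square root of the brute-force work, for every $\varphi$. By \cref{thm:query}, no algorithm that merely evaluates $\varphi$ can do this. We hypothesize that access to the code of $\varphi$ does not help.

\begin{hypothesis}[Nested Lookup Hypothesis with exponent $\gamma$]
\label{hyp}
For every sufficiently large $k$ there is $\delta>0$ such that $\NLk$ has no randomized algorithm with work $O(2^{\gamma kJ})$ and depth $O(2^{\delta J})$.
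\end{hypothesis}

Taking $\beta=\delta/k$ in \cref{thm:reduction} gives our second main result.

\begin{corollary}
\label{cor:pram}
If the Nested Lookup Hypothesis holds for some $\gamma>1/2$, then reachability with $n^{1+o(1)}$ work needs depth $n^{\Omega(1)}$, even on DAGs with at most $n$ edges. If it holds for all $\gamma<1$, then for every $\epsilon>0$ there is $\beta>0$ such that no algorithm has both work $O(n^{2-\epsilon})$ and depth $O(n^\beta)$ on these DAGs.
\end{corollary}

The second statement says that the transitive closure bottleneck is inherent. It is tight if the matrix multiplication exponent is $2$.

\subsection{Prior Work}
\label{sec:related}

\paragraph{Parallel reachability.}
Fineman~\cite{Fin18} obtained near-linear work and sublinear depth, and \cite{JLS19} improved the depth to $n^{1/2+o(1)}$. Recent work lowers the depth on non-sparse graphs~\cite{ABGS26} and the work in polylogarithmic depth~\cite{KP26}. Lower bounds are known for shortcuts~\cite{Hes03,HP21,BH23,HXX25} and certified shortcuts~\cite{HRZ26}, and also for Steiner shortcuts and monotone circuits~\cite{BFHHS26}. We know of no earlier polynomial depth lower bound, conditional or not, for unrestricted algorithms.

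\paragraph{Distributed reachability.}
The $\tilde\Omega(\sqrt n+D)$ lower bound of~\cite{PR00,Elk06,DHK12} simulates an algorithm by a two-party protocol across a bundle of long paths. Nanongkai, Das Sarma and Pandurangan~\cite{NDP11} observed, in their work on random walks, that a large diameter also limits the number of messages in such a simulation. We use both ideas in \cref{sec:congest}. \cref{tab:congest} summarizes the bounds.

\begin{table}[t]
\centering
\begin{tabular}{c|c|c}
\hline
 & Rounds & \\
\hline
Upper bounds & $\tilde O(\sqrt nD^{1/4}+D)$ & \cite{GU15}, \cite{CM22}$^*$\\
 & $\tilde O(\sqrt n+n^{1/3+o(1)}D^{2/3})$ & \cite{JLS19}\\
 & $\tilde O(\sqrt n+n^{2/5+o(1)}D^{2/5}+D)$ & \cite{CF23}$^*$\\
\hline
Lower bounds & $\tilde\Omega(\sqrt n+D)$ & \cite{DHK12}$^*$\\
 & $\Omega(n^\lambda)$ at $D=O(n^{\lambda-c})$, for all $\lambda<2/3$ & \textbf{This paper}$^*$\\
\hline
\end{tabular}
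\caption{Reachability in CONGEST ($^*$: also exact shortest paths).}
\label{tab:congest}
\end{table}

\paragraph{Techniques.}
Using convexity to make paths unique goes back to Behrend~\cite{Beh46} and Hesse~\cite{Hes03}. Assadi and Raz~\cite{AR20} hid an edge by combining a choice on the source side with a choice on the target side, and Chen et al.~\cite{CKP21} built a recursive hiding construction. These works and~\cite{GO16} give at most logarithmic bounds on the number of rounds. To pass from queries to communication we use lifting~\cite{GLMWZ16,GPW20,CFKMP21}. The dependencies among the leaves in \cref{def:nested} follow the same pattern as in the proofs of sequential work of Cohen and Pietrzak~\cite{CP18}. Their labels are too long to guess. Our addresses have constant length, so guessing does help, and \cref{thm:query} needs a different analysis.

\subsection{Discussion}
\label{sec:discuss}

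\paragraph{The construction.}
A vertex stores $\log n$ bits, but a critical path in Hesse's graphs is specified by a position and a direction, which together can carry almost $2\log n$ bits. No vertex records the direction. Convexity keeps it constant all the same, so it acts as a second register. To load an address $(\ba,\bb)$, we test $\ba$, follow a straight line from $\ba$ to $\bb$, and then test $\bb$.

Two difficulties arise. First, a path may cheat in a test and recover the loss by taking a cheaper line. We prevent this by running the tests on a coarser lattice, where the smallest possible loss exceeds every possible gain. Second, the operation must be nested $\Theta(\log n)$ times. All levels therefore share one lattice, and each level refines it by only a constant factor.

\paragraph{Status of the hypothesis.}
\cref{thm:congest,thm:query,thm:reduction} are unconditional, and \cref{cor:pram} is not. We do not know how to derive the Nested Lookup Hypothesis from an established one such as SETH. Its support is \cref{thm:query}, together with the usual heuristic that a good explicit hash function behaves like a random oracle. The exponents $c$ and $\beta$ that we obtain are very small, and we have not optimized them.

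\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$. Logarithms are binary, bold letters denote integer vectors, and $\|\cdot\|$ is the Euclidean norm. For a dimension $d\ge2$ let $B_X=\{0,\dots,X-1\}^d$. Congruences between vectors are coordinatewise. The truth value of a statement $P$ is $[P]\in\{0,1\}$.

\paragraph{Models.}
Parallel algorithms run on a PRAM. In the CONGEST model, every vertex knows its incident edges and can send $O(\log n)$ bits per round over each of them, regardless of direction. The parameter $D$ is the diameter of the underlying undirected graph, and the vertex $t$ must output the answer. In both models, algorithms may err with probability $1/3$.

A \emph{query algorithm} works in rounds. In each round it chooses a set of queries, based on its coins and on earlier answers. In an \emph{$(R,S)$-protocol}, Alice and Bob share random coins and alternately send $R$ messages of $S\ge1$ bits each. The messages determine the output.

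\paragraph{Programs.}
A \emph{program of length $\ell$} is a DAG with layers $0,\dots,\ell$, a start node in layer $0$ and an accepting node in layer $\ell$. Its arcs join consecutive layers and are labeled by conditions. Parallel arcs are allowed. It \emph{accepts} if all conditions hold along some path from the start node to the accepting node. We discard all other isolated nodes, so a program with $w\ge1$ arcs has $O(w)$ nodes.

\paragraph{Lifting.}
We need a round-preserving lifting theorem, but only for uniform inputs. A worst-case version is Theorem~5.1 of~\cite{CFKMP21}. We prove the form below in \cref{sec:proof-lift}.

\begin{lemma}
\label{lem:lift}
Let $m\ge10$, $b=10\lceil\log m\rceil$ and $f:\{0,1\}^m\to\{0,1\}$. Alice and Bob hold $x,y\in(\{0,1\}^b)^m$, and $z_i=\langle x_i,y_i\rangle\bmod2$. Suppose that an $(R,S)$-protocol with $R\le m$ outputs $f(z)$ with probability at least $2/3$ on every input. Then there is an $R$-round query algorithm that, for uniformly random $z\in\{0,1\}^m$, reads at most $4RS$ bits of $z$ in expectation and outputs $f(z)$ with probability at least $3/5$.
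\end{lemma}

\section{Compressing Nested Lookups into a Graph}
\label{sec:compress}

In this section, we build a DAG of size about $2^{kJ/2}$ that evaluates $F(\emptyset)$. The \emph{size} of a graph means either its number of vertices, or its number of vertices and edges. Everything in this section holds under both conventions. Hidden constants are absolute.

\subsection{Networks}

\begin{definition}
\label{def:network}
A \emph{port at scale $X$} is a pair $(\bp,h)$ with \emph{position} $\bp\in B_X$ and \emph{height} $h\in\{0,\dots,X^2-1\}$. A \emph{network at scale $X$} is a DAG with a source $\pin(\bp,h)$ and a sink $\pout(\bp,h)$ for every port, all distinct, that has the following property. Whenever $\pin(\bp,h)$ reaches $\pout(\bp',h')$, the \emph{slack}
\[
h'-h-\|\bp'-\bp\|^2
\]
is nonnegative. The network has \emph{cost} $c\ge1$ if its size is at most $cX^{d+3}$.
\end{definition}

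A \emph{cell} is a pair $(\bp,\bp')\in B_X^2$. We always write $\bv=\bp'-\bp$ for its direction.

\begin{definition}
\label{def:realize}
Let $f$ be a Boolean function on a set $\cC$ of cells. A network \emph{realizes} $f$ if, for all ports $(\bp,h)$ and $(\bp',h')$ with $(\bp,\bp')\in\cC$ and $h'-h=\|\bv\|^2$, the vertex $\pin(\bp,h)$ reaches $\pout(\bp',h')$ if and only if $f(\bp,\bp')=1$.
\end{definition}

Nothing is required of pairs with positive slack or of cells outside $\cC$.

To keep graphs sparse, we change one coordinate at a time. Let $Z=\prod_iZ_i$ and $Z'=\prod_iZ'_i$ be subsets of $B_Y$. The \emph{walk from $Z$ to $Z'$ at scale $Y$} has the vertices $(i,\bz,g)$ with
\[
0\le i\le d,\qquad \bz\in Z'_1\times\dots\times Z'_i\times Z_{i+1}\times\dots\times Z_d,\qquad 0\le g<Y^2.
\]
It has an edge from $(i-1,\bz,g)$ to $(i,\bz',g')$ whenever $\bz$ and $\bz'$ agree outside coordinate $i$ and $g'=g+(z'_i-z_i)^2$. So $(0,\bz,g)$ reaches $(d,\bz',g')$ exactly when $g'=g+\|\bz'-\bz\|^2$. If all $Z_i$ and $Z_i'$ have at most $U$ elements, the walk has size $O(dU^{d+1}Y^2)$.

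\subsection{Two Ways to Compose Networks}

The first lemma runs a program along a straight line.

\begin{lemma}
\label{lem:program}
Let $\cC$ be a set of cells at scale $X$. Consider a program of length $\ell\ge1$ with $w\ge1$ arcs, in which each arc $\alpha$ is labeled by a condition $f_\alpha(\bp,\bp')$ on $\cC$. Suppose that for each arc $\alpha$, going from layer $j-1$ to layer $j$, a network of cost $c$ at scale $\ell X$ realizes
\[
\big(\ell\bp+(j-1)\bv,\ \ell\bp+j\bv\big)\mapsto f_\alpha(\bp,\bp').
\]
Then a network of cost $O(cw\ell^{d+3})$ at scale $X$ realizes the function on $\cC$ that tells whether the program accepts.
\end{lemma}

\begin{proof}
The displayed cell lies in $B_{\ell X}^2$ and determines $(\bp,\bp')$, so the assumption makes sense. For each node of the program, create one vertex per port at scale $\ell X$. For each arc, take its network. Add edges from the vertices of its tail to the corresponding sources, and from the sinks to the corresponding vertices of its head. Finally, add an edge from a new source $\pin(\bp,h)$ to $(\ell\bp,\ell h)$ at the start node, and from $(\ell\bp',\ell h')$ at the accepting node to a new sink $\pout(\bp',h')$. The size is $O(cw(\ell X)^{d+3})$.

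A path from $\pin(\bp,h)$ to $\pout(\bp',h')$ crosses the networks of $\ell$ consecutive arcs. Let $\bD_j$ be its displacements and $\eta_j\ge0$ its slacks. Since $\sum_j\bD_j=\ell\bv$,
\[
\ell\big(h'-h-\|\bv\|^2\big)=\sum_j\|\bD_j-\bv\|^2+\sum_j\eta_j .
\]
Hence the slack is nonnegative. If it is zero, then $\bD_j=\bv$ and $\eta_j=0$ for all $j$. For a cell in $\cC$, all $\ell$ conditions then hold.

Conversely, suppose that the program accepts and $h'-h=\|\bv\|^2$. The pairs $(\ell\bp+j\bv,\ell h+j\|\bv\|^2)$ are ports at scale $\ell X$. The networks along an accepting path connect them in order.
\end{proof}

The second lemma performs a lookup. Fix $A\ge1$ and put
\[
K=2dA,\qquad H=2dA^2,\qquad E(\ba,\bb)=\|\ba\|^2+\|\bb-\ba\|^2+\|\bb\|^2 .
\]
For $\ba,\bb\in B_A$, coordinate $i$ contributes $2(a_i^2+b_i^2-a_ib_i)<2A^2$ to $E$. As $d\ge2$, we get $E(\ba,\bb)<H\le K^2/4$.

\begin{lemma}
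\label{lem:lookup}
Let $\cC$ be a set of cells at scale $X$. Suppose that each cell of $\cC$ has an address $(\ba^*,\bb^*)\in B_A^2$ and a table of Boolean values $W(\bp,\bp',\ba,\bb)$ for $\ba,\bb\in B_A$. Suppose that we have the following networks, each of cost $c$.
\begin{enumerate}
\item For each $\ba\in B_A$ and $0\le e<H$, a network $\cL_{\ba,e}$ at scale $5X$ that realizes
\[(5\bp,\ 5\bp+\bv)\mapsto[\ba^*=\ba\text{ and }E(\ba^*,\bb^*)=e].\]
\item A network $\cT$ at scale $5KX$ that realizes
\[\big(K(5\bp+2\bv)+\ba,\ K(5\bp+3\bv)+\bb\big)\mapsto W(\bp,\bp',\ba,\bb).\]
\item For each $\bb\in B_A$, a network $\cR_\bb$ at scale $5X$ that realizes
\[(5\bp+4\bv,\ 5\bp')\mapsto[\bb^*=\bb].\]
\end{enumerate}
Then a network of cost $O(cd(5K)^{d+4})$ at scale $X$ realizes $(\bp,\bp')\mapsto W(\bp,\bp',\ba^*,\bb^*)$.
\end{lemma}

The table has $A^{2d}$ entries per cell, yet the cost grows by only about $A^d$. This is the source of the square root.

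\begin{proof}
Each displayed cell determines $(\bp,\bp')$. The cell of $\cT$ also determines $\ba$ and $\bb$, which are its residues modulo $K$. So the assumptions make sense.

\paragraph{Construction.}
We use walks at scale $5KX$. For each $(\ba,e)$, let $\cU_{\ba,e}$ be a walk from the points congruent to $\mathbf0$ to the points congruent to $\ba$ modulo $K$. For each $\bb$, let $\cU'_\bb$ be a walk from the points congruent to $\bb$ to those congruent to $\mathbf0$. Create new sources and sinks, and add each of the following edges whenever both of its endpoints exist:
\begin{enumerate}
\item from the new source $\pin(\bp,h)$ to $\pin(5\bp,5h)$ in $\cL_{\ba,e}$;
\item from $\pout(\bz,g)$ in $\cL_{\ba,e}$ to $(0,K\bz,K^2(g+1)-e)$ in $\cU_{\ba,e}$;
\item from $(d,\bz,g)$ in $\cU_{\ba,e}$ to $\pin(\bz,g)$ in $\cT$;
\item from $\pout(\bz,g)$ in $\cT$ to $(0,\bz,g)$ in $\cU'_\bb$;
\item from $(d,K\bz,K^2(g+1))$ in $\cU'_\bb$ to $\pin(\bz,g)$ in $\cR_\bb$;
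\item from $\pout(5\bp',5h')$ in $\cR_\bb$ to the new sink $\pout(\bp',h')$.
\end{enumerate}
There are at most $K^{d+2}$ pairs $(\ba,e)$ and at most as many vectors $\bb$. So the given networks have total size at most $3c(5KX)^{d+3}$. Each walk has size $O(dK^2(5X)^{d+3})$. The number of new edges is at most a constant times the number of vertices. This gives the claimed cost.

\paragraph{Slack.}
A path from $\pin(\bp,h)$ to $\pout(\bp',h')$ crosses $\cL_{\ba,e}$, $\cU_{\ba,e}$, $\cT$, $\cU'_\bb$ and $\cR_\bb$ for some $\ba,e,\bb$. Let $\bD_1,\dots,\bD_5$ be its five displacements, with the first and last multiplied by $K$. Let $\eta_1,\eta_3,\eta_5$ be its slacks in the three networks, which are nonnegative integers. Adding up the changes in height gives
\[
5K^2(h'-h)=\sum_j\|\bD_j\|^2+K^2(\eta_1+\eta_5)+\eta_3-e .
\]
Put $\bd_j=\bD_j-K\bv$. These vectors sum to zero, so
\begin{equation}
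\label{eq:slack}
5K^2\big(h'-h-\|\bv\|^2\big)+e=\sum_j\|\bd_j\|^2+K^2(\eta_1+\eta_5)+\eta_3 .
\end{equation}
The right side is nonnegative and $e<K^2$. Hence the integer $h'-h-\|\bv\|^2$ is nonnegative, and we have built a network.

\paragraph{Soundness.}
Suppose that the slack is zero and $(\bp,\bp')\in\cC$. The right side of \eqref{eq:slack} then equals $e<K^2/4$. Therefore $\eta_1=\eta_5=0$, and all coordinates of all $\bd_j$ are less than $K/2$ in absolute value. Modulo $K$ we have $\bd_1\equiv\bd_5\equiv\mathbf0$, $\bd_2\equiv\ba$ and $\bd_4\equiv-\bb$. It follows that
\[
\bd_1=\bd_5=\mathbf0,\qquad\bd_2=\ba,\qquad\bd_4=-\bb,\qquad\bd_3=\bb-\ba .
\]
So the path crosses $\cL_{\ba,e}$ and $\cR_\bb$ with zero slack, at the cells given in the statement. This forces $\ba=\ba^*$, $\bb=\bb^*$ and $e=E(\ba,\bb)=\sum_j\|\bd_j\|^2$. Now \eqref{eq:slack} gives $\eta_3=0$. The path thus crosses $\cT$ with zero slack at the cell of $(\bp,\bp',\ba^*,\bb^*)$, and $W(\bp,\bp',\ba^*,\bb^*)=1$.

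\paragraph{Completeness.}
Suppose that $W(\bp,\bp',\ba^*,\bb^*)=1$ and $h'-h=\|\bv\|^2$. Take $\ba=\ba^*$, $\bb=\bb^*$, $e=E(\ba,\bb)$ and the displacements found above, with zero slack in each network. The path leaves $\cL_{\ba,e}$ at height $g=5h+\|\bv\|^2$ and enters $\cU_{\ba,e}$ at height $K^2(g+1)-e>0$. The next three stages add $3K^2\|\bv\|^2+e$. They end at height $K^2(5h+4\|\bv\|^2+1)$, which is at most $K^2(5h'+1)<(5KX)^2$. So all required vertices exist. The path enters $\cR_\bb$ at height $5h+4\|\bv\|^2$ and leaves it at height $5h'$.
\end{proof}

\subsection{The Graph}

Let $A=2^\kappa$ and $k=2d\kappa$. We identify $\Sigma$ with $B_A\times B_A$ by writing the coordinates of $\ba$ and then those of $\bb$ in binary. A node is encoded symbol by symbol, using a flag for $\bot$ followed by $k$ bits.

\begin{definition}
\label{def:task}
A \emph{task of depth $i$} consists of a scale $X$, a set $\cC$ of cells, an index $\iota\in[ik+1]$, a bit $\nu$, and a node $\sigma(\bp,\bp')$ of length $i$ for each cell of $\cC$. We require \emph{locality}: for each position in the encoding, there is $r\in[d]$ such that this bit of $\sigma(\bp,\bp')$ depends only on $(p_r,p'_r)$. A network \emph{realizes the task} if it realizes $(\bp,\bp')\mapsto[F(\sigma(\bp,\bp'))_\iota=\nu]$.
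\end{definition}

\begin{theorem}
\label{thm:compress}
For every $\epsilon>0$ there is $d$ such that the following holds for all sufficiently large multiples $k$ of $2d$ and all $J$. Suppose that every task of depth $J$ is realized by a network of cost $c$. Then there is a DAG $G$ with vertices $s,t$ such that:
\begin{enumerate}
\item It has size at most $c\cdot2^{(1+\epsilon)kJ/2}$.
\item The vertex $s$ reaches $t$ if and only if $F(\emptyset)=1$.
\item It consists of networks for tasks of depth $J$, together with further vertices and edges. These tasks, vertices and edges depend only on $d$, $k$ and $J$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that all tasks of depth $i+1$ are realized with cost $c'$, and consider a task of depth $i$. For a cell with node $\sigma$, let the address $(\ba^*,\bb^*)$ be the first $k$ bits of $F(\sigma\bot)$. Writing $u=(\ba,\bb)$, define
\[
W(\bp,\bp',\ba,\bb)=\big[F(\sigma\bot)_{k+\iota}\oplus F(\sigma u)_\iota=\nu\big].
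\]
By \cref{def:nested}, $W(\bp,\bp',\ba^*,\bb^*)=[F(\sigma)_\iota=\nu]$. So it suffices to supply the networks required by \cref{lem:lookup}.

Each of the three conditions in that lemma is computed by a small program.
\begin{itemize}
\item For $\cR_\bb$, read the $k/2$ bits of $\bb^*$ and compare them with $\bb$.
\item For $\cT$, read the two bits in the definition of $W$.
\item For $\cL_{\ba,e}$, first compare $\ba^*$ with $\ba$. Then read $\bb^*$ one coordinate at a time. Store the bits of the current coordinate, and the contribution of the completed coordinates to $E(\ba,\bb^*)$. This takes at most $AH$ nodes per layer.
\end{itemize}
These programs have length at most $k$ and at most $4dkA^3$ arcs, and their shape does not depend on the cell. Every arc is labeled $[F(\sigma\bot)_{\iota'}=\nu']$ or $[F(\sigma u)_{\iota'}=\nu']$, where $\iota'$, $\nu'$ and the choice between the two forms depend only on the arc.

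Apply \cref{lem:program} to each program. The maps from cells to new cells in \cref{lem:program,lem:lookup} act injectively on each coordinate separately. Hence coordinate $r$ of a new cell determines $(p_r,p'_r)$ and, inside $\cT$, also $(a_r,b_r)$. So locality is preserved, and the function needed for each arc is that of a task of depth $i+1$. This task does not depend on the leaf values.

The two lemmas realize the original task with cost $Vc'$, where
\[
V=O\big(d(5K)^{d+4}\cdot dkA^3\cdot k^{d+3}\big)=O(d^2)\cdot(20d^2\kappa)^{d+4}\cdot A^{d+7}.
\]
Choose $d\ge\max\{2,14/\epsilon\}$. For all large $\kappa$ we then have $V\le A^{(1+\epsilon)d}=2^{(1+\epsilon)k/2}$.

Finally, consider the task of depth $0$ with $X=1$, its single cell, and $\iota=\nu=1$. By induction it is realized with cost $cV^J$. Let $s$ and $t$ be the source and the sink of its only port.
\end{proof}

\section{Lower Bound for Nested Lookups}
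\label{sec:query}

In this section, we prove \cref{thm:query}. Let $M=2^k$, and let the leaf values be independent and uniform. At any moment of an execution, call a node \emph{open} if all leaves that the recursion reads to evaluate it have been queried. Otherwise call it \emph{closed}. Thus an internal node $\sigma$ is open exactly when $\sigma\bot$ is open and $\sigma u$ is open for the address $u$ in $F(\sigma\bot)$. The answers received so far determine which nodes are open.

\begin{lemma}
\label{lem:closed}
Conditioned on the algorithm's coins and the answers so far, the value of every closed node is uniform.
\end{lemma}

\begin{proof}
Under this conditioning, the unqueried leaves are independent and uniform. We use induction from the leaves. Let $\sigma$ be a closed internal node. If $\sigma\bot$ is closed, then $(u,\mu)$ is uniform and independent of the other subtrees, so the mask makes $F(\sigma)$ uniform. Otherwise $(u,\mu)$ is fixed and $\sigma u$ is closed. Then $F(\sigma u)$ is uniform, and hence so is $F(\sigma)$.
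\end{proof}

An algorithm may work on all $M$ candidate addresses while it is still computing the right one. To account for this, we charge $q^\alpha$ for a round with $q$ queries, where $0<\alpha\le1$. The \emph{charge} of an execution is the sum over its rounds.

\begin{lemma}
\label{lem:charge}
Let $\sigma$ be a node of length $J-j$. If a query algorithm opens $\sigma$ with probability $p$, then its expected charge is at least $(2-M^{-\alpha})^jp$.
\end{lemma}

\begin{proof}
For $j=0$, opening a leaf takes a query. Let $j\ge1$ and $C=(2-M^{-\alpha})^{j-1}$. Let $q_r$ be the number of queries in round $r$, and let $q_{r,u'}$ count those below $\sigma u'$. Call a round \emph{early} if $\sigma\bot$ is closed at its start. Let $P$ be the charge of the early rounds and $Q$ the charge of the others.

The early rounds alone open $\sigma\bot$ with probability at least $p$. By induction,
\begin{equation}
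\label{eq:early}
\E[P]\ge Cp .
\end{equation}

Next, let $u$ be the true address. Consider the following algorithm for a single subtree of height $j-1$. It samples the leaves below $\sigma\bot$ privately and computes $u$. It places its own input below $\sigma u$, samples all remaining leaves, and simulates the given algorithm. The simulated input is uniform, and the subtree is opened with probability at least $p$. By induction,
\[
Cp\le\E\Big[\sum_rq_{r,u}^\alpha\Big]\le\E\Big[\sum_{r\text{ early}}q_{r,u}^\alpha\Big]+\E[Q].
\]
Condition on the coins and answers before round $r$. This fixes whether the round is early and which queries it makes. If it is early, then $u$ is uniform by \cref{lem:closed}. By concavity, the conditional expectation of $q_{r,u}^\alpha$ is then at most $(q_r/M)^\alpha$. Therefore
\begin{equation}
\label{eq:late}
M^{-\alpha}\E[P]+\E[Q]\ge Cp .
\end{equation}
Adding $1-M^{-\alpha}$ times \eqref{eq:early} to \eqref{eq:late} gives $\E[P+Q]\ge(2-M^{-\alpha})Cp$.
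\end{proof}

\begin{proof}[Proof of \cref{thm:query}]
Suppose that the algorithm uses $R$ rounds and opens the root with probability $p$. By \cref{lem:closed}, it succeeds with probability at most $(1+p)/2$, so $p\ge1/5$.

Put $x=(1-\gamma)/2$ and $\alpha=x/\ln M<1$. By concavity, the expected charge is at most $R\cdot(M^{\gamma J})^\alpha=Re^{\gamma xJ}$. The function $\ln(2-e^{-x})$ has value $0$ and derivative $1$ at $0$, and its second derivative is at least $-2$ for $x\ge0$. So $2-M^{-\alpha}=2-e^{-x}\ge e^{x-x^2}$. Now \cref{lem:charge} gives
\[
R\ge\tfrac15\exp\big((x-x^2-\gamma x)J\big)=\tfrac15\exp\big((1-\gamma)^2J/4\big).\qedhere
\]
\end{proof}

\section{Lower Bound for Parallel Reachability}
\label{sec:pram}

In this section, we prove \cref{thm:reduction}. Here size counts both vertices and edges. A sparse graph has no room for one edge per leaf. However, a branching program reads one bit at a time, and by locality each bit can be read from a move in a single coordinate.

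\begin{lemma}
\label{lem:leaf-sparse}
Suppose that the leaf values are given by a branching program $\varphi$ with $\Lambda$ nodes. Then every task of depth $J$ is realized by a network of cost $O(d\Lambda^{d+5})$.
\end{lemma}

\begin{proof}
First consider a function $f$ on cells at scale $Y$ that depends only on $(p_r,p'_r)$. Take the walk from $B_Y$ to $B_Y$, with its first and last layers as sources and sinks. In step $r$, keep an edge only if $f$ accepts its move from $p_r$ to $p'_r$. This is a network of cost $O(d)$ that realizes $f$.

Now fix a task. Unroll $\varphi$ into a program of length $\Lambda$ with $O(\Lambda^2)$ arcs that accepts when the output is $\nu$. Since $\iota$ is fixed, each label is either a constant or a test of one bit of $\sigma(\bp,\bp')$. So it depends on one coordinate pair of the cell. This remains true for the cells at scale $\Lambda X$ used in \cref{lem:program}. That lemma and the previous paragraph give the claim.
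\end{proof}

\begin{proof}[Proof of \cref{thm:reduction}]
Choose $\epsilon>0$ with $\rho(1+\epsilon)<2\gamma$, so that $\epsilon<1$. Take $d$ and any admissible $k$ from \cref{thm:compress}. Given an instance of $\NLk$, apply that theorem with \cref{lem:leaf-sparse} and $\Lambda\le2^{\sqrt J}$. We obtain a DAG $G$ of size at most
\[
n=2^{(1+\epsilon)kJ/2+O(\sqrt J)}
\]
in which $s$ reaches $t$ exactly when $F(\emptyset)=1$. Here and below, constants may depend on $d$ and $k$. This bound also counts the edges discarded from the walks in \cref{lem:leaf-sparse}. Pad $G$ with isolated vertices so that it has $n$ vertices.

We can write $G$ down with $n\cdot\poly(J,\Lambda)$ work and $\poly(J,\Lambda)$ depth. Expand the $O(J)$ levels of the construction from the top, treating all networks of a level in parallel, and number the vertices by prefix sums. The sequence of choices leading to a network determines its scale, and all edges other than the tests of \cref{lem:leaf-sparse} are given by explicit formulas. To evaluate a test, invert the $O(J)$ coordinate maps along this sequence and read off the required bit. If an inversion fails, the move belongs to no cell in the domain of the test, and we omit the edge.

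Now run the assumed reachability algorithm on $G$. The total work is $n^\rho\cdot2^{O(\sqrt J)}=O(2^{\gamma kJ})$. Since $n\le2^{kJ}$ for large $J$, the depth is $O(n^\beta)+2^{O(\sqrt J)}=O(2^{\beta kJ})$.
\end{proof}

\section{Lower Bound for Distributed Reachability}
\label{sec:congest}

In this section, we prove \cref{thm:congest}. Here size counts only vertices. We first split the leaves between two players, and then separate the players in a network.

\begin{lemma}
\label{lem:twoparty}
For every $\epsilon\in(0,1)$ there is $\delta>0$ such that the following holds for all large $N$. There is a DAG on $N$ vertices, including $s$ and $t$, for which this problem is hard: Alice and Bob hold subsets $E_A$ and $E_B$ of its edges, and must decide with probability at least $2/3$ whether $s$ reaches $t$ in $E_A\cup E_B$. Namely, every $(R,S)$-protocol with $S\le N^{2-\epsilon}$ has $R\ge N^\delta$.
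\end{lemma}

\begin{proof}
Take $d$ and $k$ from \cref{thm:compress} with parameter $\epsilon/4$, and put $M=2^k$. Let $J$ be the largest integer with $M^{(1+\epsilon/2)J/2}\le N$, so $J=\Theta(\log N)$. Let $m=(M+1)^J(Jk+1)$ be the number of leaf bits and $b=10\lceil\log m\rceil=O(J)$. Each leaf bit will be the inner product modulo $2$ of a $b$-bit string of Alice and a $b$-bit string of Bob.

Any function $f$ on cells is realized with cost $2$: use only the ports, and add the edge from $\pin(\bp,h)$ to $\pout(\bp',h')$ whenever the slack is zero and $f(\bp,\bp')=1$. If one player knows $f$, that player knows these edges. An inner product is computed by a program of length $2b$ with $O(b)$ arcs. It alternately reads a bit of Alice and a bit of Bob, storing the current parity and the last bit. By \cref{lem:program}, every task of depth $J$ is realized with cost $\poly(J)$, on a fixed vertex set.

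\cref{thm:compress} now gives a DAG with at most $\poly(J)\cdot M^{(1+\epsilon/4)J/2}\le N$ vertices, which we pad to $N$. Each potential edge is either always present or controlled by one player, and all potential edges together form a fixed DAG. Give the edges that are always present to Alice. A protocol for reachability then computes $F(\emptyset)$.

If $R>M^{\epsilon^2J/16}$, we are done. Otherwise $R\le m$. The choice of $J$ gives $S\le M^{(J+1)(1-\epsilon^2/4)}$, so $4RS\le M^{(1-\epsilon^2/8)J}$ for large $J$. By \cref{lem:lift}, there is an $R$-round query algorithm for $F(\emptyset)$ with at most this many expected queries and success probability at least $3/5$. \cref{thm:query} with $\gamma=1-\epsilon^2/8$ gives $R\ge\frac15\exp(\epsilon^4J/256)=N^{\Omega(1)}$.
\end{proof}

\begin{proof}[Proof of \cref{thm:congest}]
Since $\lambda<2/3$, there is $\epsilon\in(0,1)$ with $\lambda<(2-\epsilon)(1-\lambda)$. Take $\delta$ from \cref{lem:twoparty} and set
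\[
c=\tfrac12\min\{\lambda,\delta(1-\lambda)\},\qquad\Delta=\lceil n^{\lambda-c}\rceil,\qquad\ell=4\Delta\lceil n^c\rceil,\qquad N=\Big\lfloor\frac n{3\ell}\Big\rfloor .
\]
Then $\ell=\Theta(n^\lambda)$ and $N=\Theta(n^{1-\lambda})$.

\paragraph{The network.}
For each of the $N$ vertices $v$ in \cref{lem:twoparty}, create a path $v_0,\dots,v_\ell$ with edges in both directions. Place the edges of $E_A$ on the vertices $v_0$ and those of $E_B$ on the vertices $v_\ell$. For every multiple $j$ of $\Delta$ with $0\le j\le\ell$, add a \emph{hub} with an edge to each $v_j$. Add a \emph{center}, and join it to each hub by a separate \emph{spoke}, which is a path with $\Delta$ inner vertices directed toward the hub. Attach leaves to the center until there are $n$ vertices.

Every vertex is within $2\Delta+2$ hops of the center, so the diameter is $O(n^{\lambda-c})$. No hub is reachable from $s_0$. Hence $s_0$ reaches $t_\ell$ if and only if $s$ reaches $t$ in $E_A\cup E_B$.

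\paragraph{The simulation.}
Suppose that an algorithm decides this within $\ell/4$ rounds. Alice and Bob simulate it using their shared coins. Let \emph{column} $j$ consist of all vertices $v_j$, together with the hub and the inner spoke vertices at $j$, if any. Apart from the center, a column is adjacent only to the neighboring columns. Alice knows the initial state of all columns except $\ell$, and Bob knows all except $0$.

Suppose that both know the center's messages in rounds $1,\dots,r$. By induction on $r$, Alice can then simulate $r$ rounds of every column $j<\ell-r$, and Bob can do so for every column $j>r$. Throughout the execution, Alice therefore covers the columns $j\le\ell/2$ and Bob covers the others.

Divide the execution into $\lceil n^c\rceil$ phases of $\Delta$ rounds. After each phase, each player announces the messages that the hubs in that player's half sent into their spokes during the phase. These messages are the only input to the spokes and the center, and they need at least $\Delta$ more rounds to reach the center. So the announcements up to one phase determine all messages of the center in the next phase, and the simulation can continue. In the end Bob knows the output of $t_\ell$ and appends it to his last message.

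Each announcement has $O((\ell/\Delta)\cdot\Delta\log n)=O(n^\lambda\log n)\le N^{2-\epsilon}$ bits. There are $2\lceil n^c\rceil<N^\delta$ announcements. For large $n$ this contradicts \cref{lem:twoparty}, so more than $\ell/4=\Omega(n^\lambda)$ rounds are needed.

\paragraph{Exact distances.}
Let $\pi$ be a topological numbering of the DAG in \cref{lem:twoparty} by $[N]$. Forget all directions in the network. Give an edge $(u,v)$ of $E_A$ or $E_B$ the weight $n(\pi(v)-\pi(u))$, the edges of the long paths weight $1$, and all other edges weight $n^3$.

If $s$ reaches $t$, the distance from $s_0$ to $t_\ell$ is less than $n(\pi(t)-\pi(s)+1)$, because the long paths have fewer than $n$ edges in total. Otherwise, every path from $s_0$ to $t_\ell$ uses an edge of weight $n^3$ or traverses an edge of $E_A\cup E_B$ backwards. Its length is then at least $n(\pi(t)-\pi(s)+2)$. So the distance decides reachability, and the same simulation applies.
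\end{proof}

\begin{thebibliography}{CFKMP21}
\small

\bibitem[ABGS26]{ABGS26}
V.~Ashvinkumar, A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak. Parallel reachability and shortest paths on non-sparse digraphs: Near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.

\bibitem[AR20]{AR20}
S.~Assadi and R.~Raz. Near-quadratic lower bounds for two-pass graph streaming algorithms. In \emph{FOCS}, 2020.

\bibitem[Beh46]{Beh46}
F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 1946.

\bibitem[BFHHS26]{BFHHS26}
A.~Bernstein, H.~Fleischmann, B.~Haeupler, G.~Hoppenworth, and T.~Saranurak. Polynomial lower bounds for Steiner shortcuts via test functions. arXiv:2611.07043, 2026.

\bibitem[BFKL21]{BFKL21}
R.~Becker, S.~Forster, A.~Karrenbauer, and C.~Lenzen. Near-optimal approximate shortest paths and transshipment in distributed and streaming models. \emph{SIAM J. Comput.}, 2021.

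\bibitem[BH23]{BH23}
G.~Bodwin and G.~Hoppenworth. Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt n$ barrier. In \emph{FOCS}, 2023.

\bibitem[CF23]{CF23}
N.~Cao and J.~T. Fineman. Parallel exact shortest paths in almost linear work and square root depth. In \emph{SODA}, 2023.

\bibitem[CFKMP21]{CFKMP21}
A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J. Comput.}, 2021. arXiv:1904.13056.

\bibitem[CKP+21]{CKP21}
L.~Chen, G.~Kol, D.~Paramonov, R.~R. Saxena, Z.~Song, and H.~Yu. Almost optimal super-constant-pass streaming lower bounds for reachability. In \emph{STOC}, 2021.

\bibitem[CM22]{CM22}
S.~Chechik and D.~Mukhtar. Single-source shortest paths in the CONGEST model with improved bounds. \emph{Distributed Computing}, 2022.

\bibitem[CP18]{CP18}
B.~Cohen and K.~Pietrzak. Simple proofs of sequential work. In \emph{EUROCRYPT}, 2018.

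\bibitem[DHK+12]{DHK12}
A.~Das Sarma, S.~Holzer, L.~Kor, A.~Korman, D.~Nanongkai, G.~Pandurangan, D.~Peleg, and R.~Wattenhofer. Distributed verification and hardness of distributed approximation. \emph{SIAM J. Comput.}, 2012.

\bibitem[Elk06]{Elk06}
M.~Elkin. An unconditional lower bound on the time-approximation trade-off for the distributed minimum spanning tree problem. \emph{SIAM J. Comput.}, 2006.

\bibitem[Fin18]{Fin18}
J.~T. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. In \emph{STOC}, 2018.

\bibitem[GLM+16]{GLMWZ16}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 2016.

\bibitem[GO16]{GO16}
V.~Guruswami and K.~Onak. Superlinear lower bounds for multipass graph processing. \emph{Algorithmica}, 2016.

\bibitem[GPW20]{GPW20}
M.~G\"o\"os, T.~Pitassi, and T.~Watson. Query-to-communication lifting for BPP. \emph{SIAM J. Comput.}, 2020.

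\bibitem[GU15]{GU15}
M.~Ghaffari and R.~Udwani. Brief announcement: Distributed single-source reachability. In \emph{PODC}, 2015.

\bibitem[Hes03]{Hes03}
W.~Hesse. Directed graphs requiring large numbers of shortcuts. In \emph{SODA}, 2003.

\bibitem[HLMT26]{HLMT26}
G.~Hoppenworth, G.~Z. Li, S.~Mahabadi, and J.~Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.

\bibitem[HP21]{HP21}
S.-E. Huang and S.~Pettie. Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts. \emph{SIAM J. Discrete Math.}, 2021.

\bibitem[HRZ26]{HRZ26}
B.~Haeupler, A.~Roeyskoe, and Z.~Zhang. Better diameter bounds for efficient shortcuts and a structural criterion for constructiveness. arXiv:2602.10747, 2026.

\bibitem[HXX25]{HXX25}
G.~Hoppenworth, Y.~Xu, and Z.~Xu. New separations and reductions for directed hopsets and preservers. In \emph{SODA}, 2025.

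\bibitem[JLS19]{JLS19}
A.~Jambulapati, Y.~P. Liu, and A.~Sidford. Parallel reachability in almost linear work and square root depth. In \emph{FOCS}, 2019.

\bibitem[KP26]{KP26}
S.~Kogan and M.~Parter. $\tilde O(1)$-depth parallel reachability faster than transitive closure. arXiv:2608.13231, 2026.

\bibitem[KR90]{KR90}
R.~M. Karp and V.~Ramachandran. Parallel algorithms for shared-memory machines. In \emph{Handbook of Theoretical Computer Science, Volume A}, 1990.

\bibitem[NDP11]{NDP11}
D.~Nanongkai, A.~Das Sarma, and G.~Pandurangan. A tight unconditional lower bound on distributed random walk computation. In \emph{PODC}, 2011.

\bibitem[PR00]{PR00}
D.~Peleg and V.~Rubinovich. A near-tight lower bound on the time complexity of distributed minimum-weight spanning tree construction. \emph{SIAM J. Comput.}, 2000.

\end{thebibliography}

\appendix

\section{Deferred Proofs}

\subsection{Proof of \cref{lem:lift}}
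\label{sec:proof-lift}

We use blockwise density from~\cite{GLMWZ16} and the density-restoring partition from~\cite{GPW20}. Let $(x,y)$ be uniform, and fix the coins so that the protocol still succeeds with probability at least $2/3$.

Let $X\subseteq(\{0,1\}^b)^m$ be nonempty, and suppose that all its elements agree on the blocks in $I\subseteq[m]$. Its \emph{deficiency} is $b(m-|I|)-\log|X|\ge0$. We call $X$ \emph{dense off $I$} if a uniform $x\in X$ satisfies $\Pr[x_T=w]\le2^{-0.9b|T|}$ for all $T\subseteq[m]\setminus I$ and all $w$.

\paragraph{Dense sets give uniform bits.}
Let $x$ and $y$ be independent and uniform on sets that are dense off $I_A$ and $I_B$, respectively. Let $I=I_A\cup I_B$. For nonempty $T\subseteq[m]\setminus I$, the Cauchy--Schwarz inequality and Parseval's identity give
\[
\Big(\E_x\big|\E_y(-1)^{\langle x_T,y_T\rangle}\big|\Big)^2\le2^{-0.9b|T|}\sum_w\big(\E_y(-1)^{\langle w,y_T\rangle}\big)^2=2^{0.1b|T|}\sum_w\Pr[y_T=w]^2\le2^{-0.8b|T|}.
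\]
The total variation distance of a random bit string from uniform is at most the sum of the absolute biases of its nonempty parities. So $(x,z_{[m]\setminus I})$ is within distance
\[
\xi=(1+2^{-0.4b})^m-1\le2m^{-3}
\]
of $x$ paired with an independent uniform string. The same holds with $y$ in place of $x$.

\paragraph{Restoring density.}
Given $X$ and $I$, choose an inclusion-maximal $T\subseteq[m]\setminus I$, possibly empty, such that $\Pr[x_T=w]\ge2^{-0.9b|T|}$ for some $w$. By maximality, the part $\{x\in X:x_T=w\}$ is dense off $I\cup T$. Remove this part and repeat on the remaining set, with the original $I$.

Suppose that a fraction $\tau$ of $X$ remained just before a part was removed. The deficiency of the part, relative to $I\cup T$, exceeds that of $X$ by at most $\log(1/\tau)-0.1b|T|$. For the part containing a uniform element of $X$, we have $\E[\log(1/\tau)]\le\int_0^1\log(1/\tau)\,d\tau<2$.

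\paragraph{A refined protocol.}
We maintain the rectangle $X\times Y$ of inputs consistent with the transcript, with $X$ dense off $I_A$ and $Y$ dense off $I_B$. Initially $I_A=I_B=\emptyset$. On her turn, Alice announces the following:
\begin{enumerate}
\item The bits $z_i$ for the blocks that Bob added to $I_B$ on his last turn. She knows them, since $y_i$ is constant on $Y$.
\item Her message in the original protocol.
\item The part containing $x$ in the partition above, applied to her current set. She adds its set $T$ to $I_A$.
\end{enumerate}
Bob's turns are symmetric. Let $\Pi_r$ be the transcript after $r$ turns, and let $I_r$ be the set $I_A\cup I_B$ at that time.

Announcing $j$ bits increases the expected deficiency by at most $j$. Both deficiencies start at zero, so at the end
\[
0\le R(S+2)+(1-0.1b)\,\E\big[|I_A|+|I_B|\big].
\]
Since $b\ge20$, we get $\E|I_R|\le R(S+2)$.

\paragraph{The query algorithm.}
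In round $r$, the algorithm samples $\Pi_r$ from its conditional distribution in the refined protocol, given $\Pi_{r-1}$ and $z_{I_{r-1}}$. It then queries $z$ on $I_r\setminus I_{r-1}$. If the conditioning event is impossible, it continues arbitrarily. It finally outputs the answer determined by $\Pi_R$.

We compare the distribution of $(\Pi_r,z)$ in the protocol with its distribution in the algorithm, where $z$ is uniform. For $r=0$ their distance is at most $\xi$. Given $\Pi_{r-1}$, the pair $(\Pi_r,z_{I_{r-1}})$ is a function of the speaker's input. Indeed, the speaker can compute $z_i$ on the blocks fixed by the other player, and $z_i$ has already been announced on the speaker's own fixed blocks. Hence, in the protocol, the remaining bits of $z$ are within distance $\xi$ of being uniform and independent of this pair. Resampling $\Pi_r$ given only $\Pi_{r-1}$ and $z_{I_{r-1}}$ therefore changes the joint distribution by at most $2\xi$.

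By induction, the final distance is at most $(2R+1)\xi\le6/m^2$. The algorithm thus succeeds with probability at least $2/3-6/m^2\ge3/5$. It never reads more than $m$ bits, so its expected number of queries is at most $R(S+2)+6/m\le4RS$. \qed

\end{document}
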